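\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\U}{\mathrm U}
\newcommand{\bV}{\mathbf V}
\newcommand{\bW}{\mathbf W}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Spr}{\mathrm{Spr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\hf}{\tfrac12}

\begin{document}
\title[Tempered quotients for real unitary groups]{Tempered quotients of irreducible representations of real unitary groups}
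\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the tempered Bessel quotients, in every corank, of an arbitrary irreducible Casselman--Wallach representation of $\U(p,q)$. In particular, we find all tempered quotients of its restriction to $\U(p-1,q)$. At integral infinitesimal character, the answer is the Gan--Gross--Prasad sign rule together with a bracket-matching condition on the two Langlands parameters. The representation need not be unitary or generic, and its infinitesimal character may be singular.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivations}
Chan, Wu, Yu and Zhang \cite{CWYZ26} develop the smooth Casselman--Jacquet functor and the real Bernstein--Zelevinsky filtration as tools for branching laws. Their model is the $p$-adic general linear group, for which the quotients of every irreducible representation are known \cite{Ch22}. This article treats the branching problem for real unitary groups, which have no mirabolic subgroup. We take from \cite{CWYZ26} the question and the Lefschetz principle, but our methods are different.

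For unitary groups the multiplicities are at most one \cite{SZ12,JSZ10}. They are known when both representations are tempered or lie in generic $L$-packets \cite{GGP12,He17,BP20,Xu23,Xu}, and for standard modules \cite{Che23}. The non-tempered conjecture of \cite{GGP20} concerns parameters of Arthur type; see \cite{CC25,CCW26} for recent work on it. Arbitrary Langlands quotients have mainly been studied in real rank one, as in \cite{KSp18} for orthogonal groups. The difficulty is to decide when the functional on a standard module descends to its Langlands quotient. We decide this, in all ranks and signatures, whenever one of the two representations is tempered.

\subsection{Main results}
Let $G=\U(p,q)$ and $G'=\U(p',q')$ with $(p-q)-(p'-q')=\pm1$. Put $n=p+q$ and $n'=p'+q'$; either may be the larger. For irreducible Casselman--Wallach representations $\pi$ of $G$ and $\sigma$ of $G'$, let $m(\pi,\sigma)$ be the dimension of the space of Bessel functionals on $\pi\widehat\otimes\sigma^\vee$. If $n=n'+1$, then $m(\pi,\sigma)=\dim\Hom_{G'}(\pi,\sigma)$. Let $\pi_0$ be the tempered representation of a unitary group occurring in the Langlands datum of $\pi$.

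For $a+c\in\Z$, put $\chi_{a,c}(z)=z^a\bar z^{-c}$. The $L$-parameter $\phi$ of $\pi$ is a sum of $n$ such characters of $\C^\times$, stable under $(a,c)\mapsto(c,a)$. The numbers $a$ form the infinitesimal character, and we call them \emph{exponents}. A summand is \emph{integral} if $a\in\frac{n-1}2+\Z$. The integral part of $\phi$ consists of
\begin{itemize}
\item \emph{arcs} $\chi_{a,c}\oplus\chi_{c,a}$ with $c<a$, drawn as open intervals $(c,a)$;
\item \emph{points} $\chi_{f,f}$. A point is \emph{covered} if $f$ lies in some arc.
\end{itemize}
Let $\psi$ be the parameter of $\sigma$. Its points lie in $\frac n2+\Z$, and it has no arcs if $\sigma$ is tempered.

We form a word $w(\phi,\psi)$ by reading the real line from left to right. Each arc $(c,a)$ of $\phi$ gives an opening bracket at $c$ and a closing bracket at $a$. Each covered point of $\phi$ gives a bar $|$, and each point of $\psi$ gives a bullet $\bullet$. At a single position, closing brackets come first, then bars, then opening brackets.

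\begin{definition}
Read every bar as $)($ and match the brackets in the usual way. The word is \emph{balanced} if every matched pair encloses at least as many bullets as matched pairs, the pair itself being counted.
\end{definition}

\begin{theorem}\label{main}
Let $\pi$ be any irreducible Casselman--Wallach representation of $G$, and let $\sigma$ be an irreducible tempered representation of $G'$. Then $m(\pi,\sigma)\ne0$ if and only if the following hold:
\begin{enumerate}
\item[(a)] $m(\pi_0,\sigma)\neq0$;
\item[(b)] $\phi$ has no two arcs $(c,a)$, $(c',a')$ with $c<c'<a'<a$;
\item[(c)] $w(\phi,\psi)$ is balanced;
\item[(d)] the quadratic map $\mu$ of \eqref{mu}, built from the non-integral summands, is dominant.
\end{enumerate}
\end{theorem}

\begin{remark}\label{signs}
Condition (a) is the tempered Gan--Gross--Prasad rule \cite{He17,Xu23}. For given parameters it holds for exactly one pair on the relevant pure inner forms. If $\pi_0$ and $\sigma$ are discrete series, their Harish-Chandra parameters give each point a sign. In the merged list of points, the rule requires opposite signs for neighbours from the same parameter and equal signs for neighbours from different parameters.

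Condition (d) is a condition on the rank of an explicit Jacobian matrix. It is empty when the infinitesimal character of $\pi$ is integral.
\end{remark}

The proof passes through a sheaf on the space of parameters. The terms below are defined in Section~\ref{prelim}.

\begin{theorem}\label{criterion}
For arbitrary irreducible $\pi$ and $\sigma$, we have $m(\pi,\sigma)\neq0$ if and only if $m(\pi_0,\sigma_0)\ne0$ and the Gaussian sheaf $\G_{\phi,\psi}$ is primitive.
\end{theorem}

\begin{remark}
We do not have a combinatorial form of this criterion when neither representation is tempered.
\end{remark}

The appearance of such a sheaf is suggested by relative Langlands duality \cite{BZSV24}; it is a relative of the theta sheaf of \cite{Ly06}. We reach it through the Hecke algebra functors of \cite{EFM09,CT11}, in the spirit of \cite{CW}, and the comparison of real and $p$-adic parameter spaces in \cite{DHXZ26}.

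\subsection{Guiding examples}

\begin{example}(Rank one) Let $G=\U(p,1)$ and $G'=\U(p)$. There is at most one arc, and the covered points cut it into pieces. Condition (c) asks for a point of $\psi$ in each piece, which is an interlacing condition on $K$-types. The trivial representations of $\U(2,1)$ and $\U(2)$ give the word $(\bullet|\bullet)$. Their $L$-parameters are of Arthur type, but do not form a relevant pair in the sense of \cite{GGP20}.
\end{example}

\begin{example}(Two arcs over a point) Let $G=\U(3,2)$, and let $\phi$ consist of two equal arcs and a covered point. Inside the arcs the word is $((\bullet^i|\bullet^j))$. It is balanced exactly when $i,j\geq1$ and $i+j\ge3$.
\end{example}

\begin{example}(Crossing arcs) On $\U(3,3)$, three arcs in a chain of overlaps can give $((\bullet)(\bullet))$. Every arc and every overlap contains a point of $\psi$, yet the multiplicity is zero.
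\end{example}

\subsection{Relations of key results}
\begin{itemize}
\item Proposition~\ref{generators} finds explicit vectors in the Hecke module of coinvariants. Lemma~\ref{generation} shows that their geometric counterparts generate the module attached to the Gaussian sheaf. These give Theorem~\ref{criterion}.
\item A vanishing cycle argument (Lemma~\ref{kill}) and a parity argument show that (c) is sufficient (Proposition~\ref{sufficient}).
\item An inequality from the Capelli identity (Lemma~\ref{capelli}) and a bound from the annihilator of $\pi$ show that (c) is necessary (Proposition~\ref{necessary}).
\end{itemize}

\subsection{Organization of the article}
Part~1 proves Theorem~\ref{criterion}. Section~\ref{prelim} defines the sheaf, Sections~\ref{hecke}--\ref{quasisplit} treat quasi-split groups, and Section~\ref{signature} treats all signatures and coranks. Part~2 deduces Theorem~\ref{main}.

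\part{A geometric criterion}

\section{Preliminaries}\label{prelim}

\subsection{Parameters as bilinear forms}\label{forms}
Let $V_\phi$ be the space of $\phi$, with a basis of vectors $v$ of weights $\chi_{a_v,c_v}$. Grade it by the class $\kappa$ of $a_v$ in $\C/\Z$. Let $F^t$ be the span of the $v$ with $a_v\in t+\Z_{\ge0}$, and let $Q$ be the stabilizer of all the $F^t$. Let $\mathcal B$ be the variety of non-degenerate bilinear forms that pair the class $\kappa$ with $-\kappa$ and satisfy
\[\beta(v,v')=(-1)^{n-1}e^{2\pi i\kappa}\beta(v',v)\qquad(v\text{ of class }\kappa).\]
Then $[\mathcal B/Q]$ is the geometric parameter space of \cite{ABV92}. Its orbits are the $L$-parameters with the infinitesimal character of $\phi$.

The orbit of $\phi$ contains a form $\beta_\phi$ pairing each basis vector $v$ with a single basis vector $v^\dagger$, of weight $\chi_{c_v,a_v}$. We arrange that $v^\dagger=v$ exactly for the points. Write $v\prec v'$ if $a_{v'}-a_v$ and $c_v-c_{v'}$ are positive integers. Computing the tangent space of the orbit gives a transversal slice $\beta_\phi+S_\phi$, where $S_\phi$ consists of the forms $y$ with the above symmetry such that
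\[y(v,v')=0\quad\text{unless}\quad v'^\dagger\prec v.\]

We use two facts from \cite{ABV92} (Theorem 1.24 and Chapters 16--17); see also \cite{DHXZ26}.
\begin{enumerate}
\item[(A1)] Irreducible representations of the pure inner forms correspond to simple equivariant local systems on orbits. The other composition factors of a standard module belong to strictly larger orbits. If the points are $f_1\le f_2\le\cdots$ and the local system has character $\eta$, then $|p-q|=|\sum_i(-1)^i\eta(f_i)|$.
\item[(A2)] The Grothendieck groups of representations and of sheaves are dual. Up to the Kottwitz sign, irreducible representations are dual to intersection complexes normalized to begin in degree $0$. The translation functor that lowers an exponent $t$ to $t-1$ is adjoint to pull-push along the correspondence that replaces $F^t$ by a hyperplane containing $F^{t+1}$.
\end{enumerate}

\subsection{Gaussian sheaves}
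Let $\rho:E\to S$ be a vector bundle with a quadratic form $q$. Put
\[\G(q)=\rho_!\,\C_{\{\re q\le0\}}.\]
Diagonalizing $q$ on the fibres gives the following properties.
\begin{enumerate}
\item[(G1)] The stalk at $y$ is a line in degree $\dim E_y+\dim\operatorname{rad}q_y$. The automorphism $-1$ of $E$ acts on it by $(-1)^{\operatorname{rank}q_y}$.
\item[(G2)] Orthogonal sums go to tensor products. A form of constant rank gives a shifted local system of rank one.
\item[(G3)] An isotropic subbundle $L$ gives a restriction map $\G(q)\to\C_S[-2\operatorname{rk}L]$. It is an isomorphism at $y$ if $L_y$ is its own orthogonal.
\item[(G4)] A section $u$ gives a Gysin map $\C_{\{\re q(u)\le0\}}[-2\operatorname{rk}E]\to\G(q)$. It is an isomorphism at $y$ if $q_y=0$.
\end{enumerate}

Let $E$ be the space of linear maps $V_\psi\to V_\phi$ that send $F^{t-1/2}$ into $F^t$ for all $t$. A pair of forms $(\beta,\beta')$ defines the quadratic form $q=\beta\otimes\beta'^{-1}$ on $E$. We define $\G_{\phi,\psi}$ to be $\G(q)$ near the origin of the slice $S_\phi\times S_\psi$. By transposition it is unchanged if $(\phi,\psi)$ is replaced by $(\psi^\vee,\phi^\vee)$.

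For basis vectors from different parameters, write $w\prec v$ if $a_v-a_w$ and $c_w-c_v$ lie in $\hf+\Z_{\ge0}$. At the origin, the radical $R$ of $q$ is spanned by the matrix units $w\mapsto v$ with $w\prec v$. Let $R^\circ\subset R$ and $S^\circ\subset S_\phi$ be the parts involving non-integral summands. The map in Theorem~\ref{main}(d) is
\begin{equation}\label{mu}
\mu:R^\circ\to(S^\circ)^*,\qquad \mu(A)(y)=(y\otimes\beta_\psi^{-1})(A,A).
\end{equation}

\subsection{Primitive complexes}
Let $K$ be a constructible complex on a complex analytic germ $(S,0)$ with stalk $\C[-k]$ at $0$. Let $\delta$ be the skyscraper sheaf at $0$, and let $\tau:K\to\delta[-k]$ be the restriction map.

\begin{definition}
$K$ is \emph{primitive} if ${}^pH^k(\tau)\neq0$.
\end{definition}

We have ${}^pH^k(\tau)=0$ exactly when $\tau$ factors through the perverse truncation of $K$ in degrees $>k$. Hence:
\begin{equation}\label{test}
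\parbox{0.85\textwidth}{$K$ is not primitive if and only if some morphism $K\to A$ with $A\in{}^pD^{>k}$ is non-zero on the stalk at $0$.}
\end{equation}
For an equivariant complex, primitivity at a point means primitivity on a transversal slice to its orbit.

\begin{lemma}\label{basic}
\begin{enumerate}
\item A primitive complex restricts to a primitive complex on every closed subgerm. Direct image by a closed embedding, and passage to the direct summand that carries the stalk at $0$, do not affect primitivity.
\item A shifted constant sheaf on a smooth curve is not primitive.
\item An external product is primitive if and only if both factors are.
\item Let $S$ be a vector space and $q_y(A)=\mu(A)(y)$ for a quadratic map $\mu:R\to S^*$. Then $\G(q)$ is primitive if and only if $\mu$ is dominant.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1)--(3) follow from \eqref{test} and the K\"unneth formula. In (4), $\G(q)$ is the Fourier--Sato transform of $\mu_!\C_R$. Up to a shift, $\tau$ is the transform of the trace map from $\mu_!\C_R$ to a shifted constant sheaf on $S^*$. The transform is perverse exact up to a shift \cite{KS90}. The trace map is non-zero on perverse cohomology exactly when it is generically non-zero, that is, when $\mu$ is dominant.
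\end{proof}

\section{The Hecke module of coinvariants}\label{hecke}

In Sections~\ref{hecke}--\ref{quasisplit}, $G=\U(m+1,m)$ and $G'=\U(m,m)$. Their standard representations are $\mathsf V=\mathsf W\oplus\C e$ and $\mathsf W$, with $e$ positive. Let $w_j$ be an orthogonal basis of $\mathsf W$. Let $(\mathfrak g,K)$ be the pair for $G\times G'$, with Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$, and let $Z$ be the centre of $U(\mathfrak g)$. Let $(\mathfrak h,K_H)$ be the pair for the diagonal copy of $G'$.

\subsection{The action}
Let $P_1$ and $P_2$ be the modules for $G$ and $G'$ induced from the trivial representations of their maximal compact subgroups. Put
\[T=\mathsf V^{\otimes d}\otimes\mathsf W^{*\otimes d'},\qquad
P=U(\mathfrak g)\otimes_{U(\mathfrak k)}T=(\mathsf V^{\otimes d}\otimes P_1)\boxtimes(\mathsf W^{*\otimes d'}\otimes P_2).\]
Number the tensor factors from the right, and let $\Omega=\sum E_{ab}\otimes E_{ba}$. Let $X_i$ be $\Omega+\frac n2$, acting between the $i$-th factor $\mathsf V$ and everything to its right. Define $Y_j$ in the same way from $\mathsf W^*$ and $\Omega+\frac{n'}2$.

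The product $\Sigma$ of two hyperoctahedral groups acts on $T$, hence on $P$. It permutes the factors, and its sign changes act by the signature matrix on $\mathsf V$ and by minus the signature matrix on $\mathsf W^*$.

Let $\HH$ be the graded Hecke algebra of $\mathrm{Sp}(2d)\times\mathrm O(2d')$. It is generated by $\mathcal P=\C[X,Y]$ and $\Sigma$, with
\[s_\alpha f-s_\alpha(f)s_\alpha=\frac{f-s_\alpha(f)}{\alpha}\qquad(\alpha=2X_1,\ X_{i+1}-X_i,\ Y_{j+1}-Y_j),\]
and $\varepsilon f=\varepsilon(f)\varepsilon$ for the sign change $\varepsilon$ of $Y_1$. We regard $\mathcal P=\HH\otimes_{\C[\Sigma]}\C$ as an $\HH$-module.

\begin{lemma}[cf.\ \cite{EFM09,CT11}]\label{action}
These operators define an action of $\HH$ on $P$. The algebra $\mathrm{End}_{\mathfrak g,K}(P)$ is generated by $\HH$ and $Z$.
\end{lemma}

\begin{proof}
The relations for permutations are the usual ones. Take $v\in\mathsf V$ and dual bases $E,E^*$ of the non-compact part of the Lie algebra. Then
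\[\Omega(v\otimes1)=\sum E^*(Ev\otimes1)-\sum E^*Ev\otimes1.\]
The first term anticommutes with the sign change $s$. In signature $(p,q)$, the operator $\sum E^*E$ is $q$ on the positive part and $p$ on the negative part. Thus $sX_1+X_1s=p-q=1$. The same calculation gives $\varepsilon Y_1+Y_1\varepsilon=0$.

The associated graded algebra of $\mathrm{End}(P)$ is $(\C[\mathfrak p]\otimes\mathrm{End}\,T)^K$. By the first fundamental theorem of invariant theory, it is generated by $\Sigma$, the tautological matrices acting in single factors, and the traces of their powers. These are the symbols of $\Sigma$, of $X_i$ and $Y_j$, and of elements of $Z$.
\end{proof}

\subsection{Explicit vectors}
Put $\M=P/\mathfrak hP$. Let $\Theta=\prod(\pm X_i\pm Y_j-\hf)$, the product being over all $i$, $j$ and all signs. It is central in $\HH$.

\begin{lemma}\label{theta}
$\Theta$ is injective on $\M$.
\end{lemma}

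\begin{proof}
By the Poincar\'e--Birkhoff--Witt theorem, $\operatorname{gr}\M$ is the space of $K_H$-equivariant polynomial maps $\mathfrak p\cap\mathfrak h^\perp\to T$. A point of $\mathfrak p\cap\mathfrak h^\perp$ is an operator $\xi$ exchanging the positive and negative parts of $\mathsf V$, together with minus its compression $\xi'$ to $\mathsf W$. The symbol of $\Theta$ is invertible wherever $\xi$ and $\xi'$ have no common eigenvalue. This happens for a Jacobi matrix with zero diagonal, in a basis that begins with $e$ and alternates in sign.
\end{proof}

A \emph{shuffle} $\omega$ is a total order on the symbols $X_i,Y_j$ that is increasing in $i$ and in $j$. Let $\Lambda_\omega$ be the set of linear forms $\lambda\pm\lambda'$, where $\{\lambda,\lambda'\}=\{X_i,Y_j\}$ and $\lambda$ comes later in $\omega$. Put
\[f_\omega=\prod_{\chi\in\Lambda_\omega}(\chi-\hf).\]
Multiplicative analogues of these products occur in \cite{KMS03}.

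\begin{proposition}\label{generators}
There is a $\Sigma$-invariant vector $u_0\in\M[\Theta^{-1}]$ such that every $f_\omega u_0$ lies in $\M$. The $\HH$-module generated by the $f_\omega u_0$ contains the image of $1\otimes T$.
\end{proposition}

\begin{proof}
Let $M_1$ and $M_2$ be modules for $G$ and $G'$. Let $E_{j0}$ be the matrix unit $e\mapsto w_j$. The maps
\begin{align*}
\mathsf a(x\otimes x')&=(e\otimes x)\otimes x',\\
\mathsf b(x\otimes x')&=\textstyle\sum_jE_{j0}x\otimes(w_j^*\otimes x'),\\
\mathsf c(x\otimes x')&=\textstyle\sum_j(w_j\otimes x)\otimes(w_j^*\otimes x')
\end{align*}
on $M_1\otimes M_2$ are $\mathfrak h$-equivariant and natural in $M_1,M_2$. They satisfy $\mathsf{ba}-\mathsf{ab}=\mathsf c$.

Write $\Omega_1,\Omega_2$ for $\Omega$ on $\mathsf V\otimes M_1$ and $\mathsf W^*\otimes M_2$. On $x\otimes x'$ we have
\[\Omega_1\mathsf c=\mathsf{ab}+\sum_{i,j}w_i\otimes E_{ji}x\otimes w_j^*\otimes x',\qquad
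\Omega_2\mathsf c=-\sum_{i,j}w_i\otimes x\otimes w_j^*\otimes E_{ji}x'.\]
So $(\Omega_1-\Omega_2)\mathsf c-\mathsf{ab}=\sum E_{ji}(w_i\otimes x\otimes w_j^*\otimes x')$, which vanishes in the coinvariants. There we obtain
\begin{equation}\label{exchange}
\mathsf{ab}=(X-Y-\hf)\mathsf c,\qquad\mathsf{ba}=(X-Y+\hf)\mathsf c.
\end{equation}

Define $u_\omega\in\M$ by applying $\mathsf a$ and $\mathsf b$ to $1\in P_1\otimes P_2$ in the order $\omega$. By \eqref{exchange}, the vector $u_0=f_\omega^{-1}u_\omega$ is independent of $\omega$ up to sign.

If all the $X_i$ come first, then $u_\omega=\mathsf b^{d'}(e^{\otimes d}\otimes1)$ is fixed by the first factor of $\Sigma$, and $f_\omega$ commutes with that factor. If all the $Y_j$ come first, the same holds for the second factor. Indeed, the $E_{j0}$ commute with each other, and $E_{j0}\cdot1=0$ when $w_j$ is positive. So $u_0$ is $\Sigma$-invariant.

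Finally, the image of $1\otimes T$ equals that of $1\otimes T^{K_H}$. By invariant theory it is zero if $d<d'$, and is otherwise spanned by the $\Sigma$-translates of $\mathsf c^{d'}\mathsf a^{d-d'}(1)$. This vector is a signed sum of the $u_\omega$.
\end{proof}

\section{Comparison with a Vogan variety}\label{vogan}

Fix the infinitesimal characters of $\pi$ and $\sigma$. Twisting both by $\det^\nu$ changes neither the multiplicity nor $\G_{\phi,\psi}$. We take $\nu$ large, and let $d$ and $d'$ be the sums of the exponents. Then any prescribed finite set of $K$-types, of modules with the infinitesimal character of $\pi\boxtimes\sigma^\vee$, occurs in $T$.

The module $P$ is projective, so $\Gamma(M)=\Hom_{\mathfrak g,K}(P,M)^*$ is exact. We may assume that it kills no irreducible module with our infinitesimal character. For $M$ of finite length with that infinitesimal character, Lemma~\ref{action} then shows that $\Gamma$ matches the quotients of $M$ with the $\HH$-submodules of $\Gamma(M)$.

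\subsection{The variety}
For $\beta\in\mathcal B$, let $\bar F^t$ be the orthogonal of $F^{1-t}$ within the class of $t$. Put $\bV_{1/2-t}=F^t/\bar F^t$. The inclusions $F^t\subset F^{t-1}$ define an operator $x$ of degree $1$ on $\bV$. Multiplying $\beta$ by $e^{\pi ij}$ on $\bV_j$ makes $\bV$ symplectic of dimension $2d$, with $x$ skew-adjoint. For $G'$ the same construction gives an orthogonal space $\bW$ of dimension $2d'$.

Let $\mathfrak L$ be the space of pairs of skew-adjoint operators of degree $1$ on $\bV$ and $\bW$. All sheaves on $\mathfrak L$ are equivariant for the graded isometries. Let $\mathcal U\subset\mathfrak L$ be the open set where the operators are injective in all degrees of negative real part. The construction identifies the quotient stack of $\mathcal U$ with the product of the two parameter spaces (cf.\ \cite{DHXZ26}).

Let $\Spr$ be the direct image of the constant sheaf from the variety of $x\in\mathfrak L$ together with complete graded $x$-stable isotropic flags in $\bV$ and $\bW$. We use the following results on graded Springer sheaves.
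\begin{enumerate}
\item[(S1)] The completed algebra $\Hom^*(\Spr,\Spr)$ is the completion $\widehat\HH$ at the central character given by the grading \cite{Lu95,So21}. Its simple modules $L_\gamma$ are the multiplicity spaces of the summands $\IC_\gamma$ of $\Spr$.
\item[(S2)] $\Spr$ has stalks and costalks in even degrees \cite{DLP88}.
\item[(S3)] The summands of $\Spr$ generate a direct factor of the equivariant derived category, the \emph{principal block} \cite{LY17,So21}.
\end{enumerate}
We normalize (S1) so that the completion of $\Hom^*(\C,\Spr)$ is $\widehat{\mathcal P}$, with $X_d$ and $Y_{d'}$ the weights of the first lines of the flags. To see that this is possible, note that $s_\alpha-1=(1-\alpha)\partial_\alpha$ on $\mathcal P$, where $\partial_\alpha$ is the Demazure operator. Up to units, this supplies the Demazure operators and Euler class operators that generate the convolution algebra in its faithful polynomial representation \cite{Sau13}.

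\begin{lemma}\label{match}
If $J$ is irreducible, then $\Gamma(J)=L_\gamma$ with $\gamma$ on the orbit in $\mathcal U$ of the parameter of $J$. A simple local system on an orbit in $\mathcal U$ lies in the principal block only if it corresponds to a representation of $G\times G'$.
\end{lemma}

\begin{proof}
On $\mathsf V\otimes M$, the generalized eigenspace of $X$ with eigenvalue $j$ is the translation of $M$ that raises an exponent $j-\hf$ to $j+\hf$. By adjunction, a generalized weight space of $\Gamma(J)$ is dual to the space of $K$-fixed vectors in a composite of lowering functors applied to $J$.

An isotropic line in $\bV_j$ killed by $x$ corresponds to a hyperplane in $F^{j+1/2}$ containing $F^{j+3/2}$. So the component of $\Spr|_{\mathcal U}$ with the same weight is obtained by the correspondences of (A2) from the constant sheaf on the closed orbit where $F=\bar F$. That sheaf is dual to the spherical irreducible representation of $G\times G'$.

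By (A2) and (S2), the dimension of the weight space is the multiplicity, in that component, of the intersection complex attached to $J$. For the other pure inner forms this multiplicity is zero. Formal characters of simple modules of graded Hecke algebras of connected groups are linearly independent \cite{EM97}. So the formal character determines the orbit.
\end{proof}

\subsection{The Gaussian sheaf}
The space $\bV\otimes\bW$ is symplectic. On its part $\mathbf M$ of degree $-\hf$, put $q_x(u)=\langle xu,u\rangle$. Let $\G=\G(q_x)$, a complex on $\mathfrak L$.

\begin{lemma}\label{witt}
On a slice at the point of $\mathcal U$ given by $(\phi,\psi)$, the complex $\G$ is a shift of $\G_{\phi,\psi}$.
\end{lemma}

\begin{proof}
Let $\mathbf M_j=\bV_j\otimes\bW_{-1/2-j}$. The form pairs $\mathbf M_j$ with $\mathbf M_{-j}$ and $\mathbf M_{-1-j}$. So $\mathbf M^+=\bigoplus_{\re j>0}\mathbf M_j$ is isotropic.

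For $\re j\le0$ and $t=\hf-j$, we have $\mathbf M_j=\Hom(F^{t-1/2}V_\psi,F^tV_\phi)$. Orthogonality to $\mathbf M^+$ says that, for $\re j<0$, the map in $\mathbf M_j$ extends the map in $\mathbf M_{j-1}$ up to sign. These equations are independent, since restriction of linear maps is surjective. Their solutions form $E$.

After splitting off a hyperbolic space, we are left with $E\oplus\bigoplus_{\re j=0}\mathbf M_j$. The second summand is non-degenerate. Splitting it off leaves $E$ with the form $\beta\otimes\beta'^{-1}$, up to a non-zero scalar on each pair of classes. Now apply (G2).
\end{proof}

\section{The quasi-split case}\label{quasisplit}

\subsection{Simple quotients of the geometric module}
Let $\F$ be the component of $\G$ in the principal block. The element $-1\in\mathrm{Sp}(\bV)$ acts trivially on that block. So $\F$ is a summand of the $(-1)$-invariant part $\G^+$ of $\G$, and its stalks are in even degrees by (G1).

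Let $\N$ be the completion of $\Hom^*(\F,\Spr)$. Define $\N_{\mathcal U'}$ in the same way on an invariant open set $\mathcal U'$. The equivariant cohomology of an orbit, with coefficients in a local system, is even. Hence, on removing closed orbits one at a time, the long exact sequences split into short ones, and the restriction and corestriction of $\Spr$ to an orbit are sums of shifted local systems. Therefore:
\begin{equation}\label{open}
\parbox{0.85\textwidth}{$\N\to\N_{\mathcal U'}$ is surjective. Its kernel is generated by the spaces $\Hom^*(\F,\IC_\gamma)$ with $\gamma$ supported outside $\mathcal U'$.}
\end{equation}
The same holds with $\Spr$ in place of $\F$.

\begin{lemma}\label{unique}
Let $\gamma=(O,\mathcal L)$. Let $D$ be a finite-dimensional $\widehat\HH$-module with socle $L_\gamma$, whose other composition factors belong to strictly larger orbits. Then $\dim\Hom(\N,D)\le1$, and this space is zero unless $\F|_O$ is a shift of $\mathcal L$.
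\end{lemma}

\begin{proof}
Let $\mathcal U'$ be the complement of the boundary of $O$. By \eqref{open}, any map $\N\to D$ factors through $\N_{\mathcal U'}$. The image of a non-zero map contains the socle, so the map is non-zero on $\Hom^*_{\mathcal U'}(\F,\IC_\gamma)=\Hom^*(\F|_O,\mathcal L)$.

Every element of this space factors through the restriction morphism $\F\to\F|_O$. Thus the map is determined by its value on that morphism. This value lies in a space whose dimension is the multiplicity in $D$ of the simple module attached to $\F|_O$.
\end{proof}

Suppose $\F_x\ne0$. Let $\gamma(x)$ consist of the orbit of $x$ and the local system given by $\F$. Taking stalks gives a non-zero module map
\[\mathrm{st}_x:\N\to D_x:=\Hom_{\mathrm{Stab}(x)}\bigl(H^*(\F_x),H^*(\Spr_x)\bigr).\]
By \eqref{open} for $\Spr$, some morphism to a shift of $\IC_{\gamma(x)}$ is non-zero on any given non-zero vector of $D_x$. So $D_x$ satisfies the hypothesis of Lemma~\ref{unique}. It follows that every simple quotient of $\N$ is the image of some $\mathrm{st}_x$.

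\begin{lemma}\label{top}
$L_{\gamma(x)}$ is a quotient of $\N$ if and only if $\G$ is primitive at $x$.
\end{lemma}

\begin{proof}
By Lemma~\ref{unique}, it is a quotient exactly when $\mathrm{st}_x$ lands in the socle. This means that every morphism $\F\to\IC_{\gamma'}[j]$, with $\gamma'$ on another orbit, vanishes at $x$.

Suppose that one does not vanish. On the slice, the perverse shift of $\IC_{\gamma'}$ has its stalk at $x$ in negative degrees. So $\G$ is not primitive, by \eqref{test}.

Suppose that all of them vanish. We have $\G\cong\rho_!\iota_*\C$, where $\iota$ is the inclusion of $\{q_x\neq1\}$. Hence $\G^+$ underlies an equivariant complex of mixed Hodge modules \cite{Sa90}. Its stalks are pure by (G3), so it has weights $\le0$. There are no non-zero morphisms from weights $\le-1$ to weights $\ge0$. The projections of the perverse cohomology sheaves to their top weights therefore lift to a morphism
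\[\G^+\to\bigoplus_i\operatorname{Gr}^W_i{}^pH^i(\G^+)[-i].\]
It is surjective on perverse cohomology and its fibre has weights $\le-1$, so it is injective on stalks. By assumption, a simple component that is non-zero at $x$ belongs to the orbit of $x$. On the slice, that component is a multiple of $\tau$ which is non-zero on perverse cohomology.
\end{proof}

\subsection{Generators}
A shuffle $\omega$ and a pair of isotropic flags determine the Lagrangian subspace $L_\omega\subset\bV\otimes\bW$ with weights $\Lambda_\omega$. If the flags are $x$-stable, then $L_\omega\cap\mathbf M$ is isotropic for $q_x$. By (G3) and adjunction we obtain an element $c_\omega\in\N$.

\begin{lemma}\label{generation}
The $c_\omega$ generate $\N_{\mathcal U}$.
\end{lemma}

\begin{proof}
By Nakayama's lemma it suffices to find, for each $x\in\mathcal U$ with $\F_x\ne0$, a shuffle with $\mathrm{st}_x(c_\omega)\neq0$. By (G3) it suffices to find $\omega$ and $x$-stable flags such that $L_\omega\cap\mathbf M$ is its own orthogonal for $q_x$.

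Write $\bV$ and $\bW$ as orthogonal sums of self-dual segments and hyperbolic pairs of segments. The self-dual segments correspond to the points. Their lengths are even in $\bV$ and odd in $\bW$. List them by length, as a word in two letters $\bV$ and $\bW$.

\emph{Claim: cancelling adjacent equal letters reduces this word to $\bV$.}

For self-dual segments $\Delta\subset\bV$ and $\Delta'\subset\bW$, the rank of $q_x$ on $(\Delta\otimes\Delta')\cap\mathbf M$ is the smaller of their lengths. Hyperbolic pairs contribute even ranks. By (G1), the character $\eta$ of $\F_x$ is
\[\eta(\Delta)=(-1)^{\#\{\Delta'\text{ shorter than }\Delta\}},\qquad\eta(\Delta')=(-1)^{\#\{\Delta\text{ longer than }\Delta'\}}.\]
For either letter, the sum in (A1) is thus, up to sign, the sum of $(-1)^i$ over the positions $i$ of that letter. Cancellation does not change it. In an alternating word its absolute value counts the letter. By Lemma~\ref{match} the two counts are $1$ and $0$, which proves the claim.

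We now construct the flags by induction on the dimension, for every $x\in\mathfrak L$ with the property in the claim. Let $\Delta\subset\bV$ be graded, isotropic and $x$-stable, and suppose that
\begin{equation}\label{onto}
x:(\Delta\otimes\bW)_{-1/2}\to(\Delta\otimes\bW)_{1/2}\quad\text{is surjective}.
\end{equation}
Then the orthogonal of $(\Delta\otimes\bW)_{-1/2}$ for $q_x$ is $(\Delta^\perp\otimes\bW)_{-1/2}$. So a solution for $(\Delta^\perp/\Delta,\bW)$ lifts: begin the flag with a flag of $\Delta$, and put its weights last in $\omega$. The same applies with $\bV$ and $\bW$ exchanged.

If there are hyperbolic pairs, choose among their segments one, $\Delta$, whose centre has the smallest real part. Its tensor product with a segment of the other space is a sum of segments whose centres have real part $\le0$. This gives \eqref{onto}. Two equal self-dual segments also form a hyperbolic pair.

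Otherwise the word is a single letter, or it has two adjacent equal letters. Let $\Delta$ be the top line of the single segment, or of the longer of the two, and let $j$ be its degree. No segment of the other space has top degree $j-\hf$, so \eqref{onto} holds. Each of these steps preserves the property in the claim.
\end{proof}

\subsection{Descent to the Langlands quotient}

\begin{proposition}\label{descent}
Let $I$ be the standard Harish-Chandra module with Langlands quotient $J=\pi\boxtimes\sigma^\vee$, and let $0\neq\ell\in\Hom_{\mathfrak h}(I,\C)$. Then $\ell$ factors through $J$ if and only if $\G_{\phi,\psi}$ is primitive.
\end{proposition}

\begin{proof}
Let $\widehat Z$ be the completion of $Z$ at the infinitesimal character. Put $A=\mathrm{End}(P)\otimes_Z\widehat Z$ and $\widehat\M=\M\otimes_Z\widehat Z$. The algebra $A$ is finite over $\widehat Z$, and its simple modules are the $\Gamma(J')$ with $J'$ irreducible. By Lemma~\ref{match}, $\HH\to A$ extends to $\widehat\HH$ and kills the idempotents of all $\IC_\gamma$ supported outside $\mathcal U$. By Lemma~\ref{theta} and flatness, $\widehat\M\subset\widehat\M[\Theta^{-1}]$.

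The Gysin map of the zero section and the map $1\mapsto u_0$ give homomorphisms
\[\N\to\widehat{\mathcal P}\to\widehat\M[\Theta^{-1}].\]
The first sends $c_\omega$ to the Euler class of $\mathbf M/(L_\omega\cap\mathbf M)$, which is a unit times $f_\omega$. The composite factors through $\N_{\mathcal U}$ by \eqref{open}. By Lemma~\ref{generation} and Proposition~\ref{generators}, its image lies in $\widehat\M$ and contains the image of $1\otimes T$.

The functional $\ell$ gives a map $\widehat\M\to\Gamma(I)$, sending $u$ to $(h\mapsto\ell(hu))$. Let $r:\N\to\Gamma(I)$ be the composite. Choose the twist so large that $\ell$ is non-zero on a $K$-type occurring in $T$. Require the same of its restriction to $\ker(I\to J)$, if that is non-zero. Then $r\ne0$, and $\ell$ factors through $J$ exactly when $r$ lands in $\Gamma(J)$.

By (A1) and Lemma~\ref{match}, Lemma~\ref{unique} applies to $D=\Gamma(I)$. So $\Gamma(J)=L_{\gamma(x)}$ for the point $x$ given by $(\phi,\psi)$, and $r$ spans $\Hom(\N,\Gamma(I))$. Hence $r$ lands in $\Gamma(J)$ exactly when $L_{\gamma(x)}$ is a quotient of $\N$. Lemmas~\ref{top} and~\ref{witt} complete the proof.
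\end{proof}

\section{All signatures and coranks}\label{signature}

\begin{lemma}\label{induce}
Proposition~\ref{descent} holds for $\U(p+1,q)\supset\U(p,q)$ whenever $p\ge q$.
\end{lemma}

\begin{proof}
We use induction on $p-q$. Add a negative basis vector to both spaces, obtaining $\widetilde G=\U(p+1,q+1)$ and $\widetilde G'=\U(p,q+1)$. This vector defines compatible $\theta$-stable parabolic subalgebras $\mathfrak q$ and $\mathfrak q'$, with nilradicals $\mathfrak u$ and $\mathfrak u'$ and Levi subgroups $\U(1)\times G$ and $\U(1)\times G'$.

Let $\mathcal R$ and $\mathcal R'$ be the cohomological induction functors that add the large exponents $b$ and $b+\hf$. They are in the good range. So they are exact and preserve irreducible, standard and costandard modules \cite[Chapters VIII, XI]{KV95}. Up to a common twist, each adds one point to the parameter. This leaves the slice unchanged and adds a constant non-degenerate summand to $E$, so primitivity is unaffected.

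It remains to give an isomorphism
\[\Hom_{\widetilde G'}(\mathcal RM,\mathcal R'M')\cong\Hom_{G'}(M,M')\]
of algebraic Hom spaces, natural in Harish-Chandra modules $M,M'$ with the given infinitesimal characters.

Write $\mathcal RM=\Pi_q(B)$ with $B=U(\widetilde{\mathfrak g})\otimes_{\bar{\mathfrak q}}M^\#$, in the notation of \cite{KV95}. The other derived Bernstein functors vanish on $B$. These functors involve only $\U(1)\times\U(q)\subset\U(q+1)$, so they commute with restriction to $\widetilde G'$. The left side is therefore $\mathrm{Ext}^q(B,\mathcal R'M')$, taken for $\widetilde{\mathfrak g}'$ and the maximal compact subgroup of $\U(1)\times G'$.

The restriction of $B$ has an increasing filtration with quotients
\[U(\widetilde{\mathfrak g}')\otimes_{\bar{\mathfrak q}'}\bigl(M^\#\otimes S^j(\mathfrak u/\mathfrak u')\bigr),\qquad j\ge0.\]
The line $\mathfrak u/\mathfrak u'$ has weight $1$ under $\U(1)$ and is trivial under $G'$. The Ext groups of these quotients are computed from $H^*(\bar{\mathfrak u}',\mathcal R'M')$. In the good range, this cohomology consists of $M'^\#$ in degree $q$ and, by the Casselman--Osborne theorem, of pieces whose $\U(1)$-weights are bounded independently of $b$ \cite{KV95,Vo81}. The modules $M^\#$ and $M'^\#$ have the same large $\U(1)$-weight. So only $j=0$ contributes, and in degree $q$ it contributes $\Hom_{G'}(M,M')$.
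\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
We use two results of \cite[Theorems 1 and 2(1)]{Che23}; see also \cite{Xu}.
\begin{enumerate}
\item The multiplicity of the standard module with quotient $\pi\boxtimes\sigma^\vee$ is $m(\pi_0,\sigma_0)$.
\item If $n'<n$, then $m(\pi,\sigma)$ is unchanged when $\sigma$ is replaced by $|\cdot|^{s_1}\times\dots\times|\cdot|^{s_r}\rtimes\sigma$, where $n'+2r=n+1$ and the $s_i$ are in general position.
\end{enumerate}
In (2), take generic $s_i$ with positive real parts. The induced representation is then irreducible. Its tempered part, the slice and the space $E$ are unchanged. Applying (2) at most twice, with the roles of the groups exchanged as needed, reduces us to the pairs of Lemma~\ref{induce}.

If $m(\pi_0,\sigma_0)=0$, then $m(\pi,\sigma)=0$ by (1). Otherwise the standard module has a continuous invariant functional, unique up to a scalar. By exactness of the Casselman--Wallach globalization, it descends to the Langlands quotient exactly when its restriction to $K$-finite vectors does. Apply Lemma~\ref{induce}.
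\end{proof}

\part{Tempered quotients}

From now on $\psi$ is tempered, so $S_\psi=0$.

\section{Reduction to a chain of quadratic forms}

Consider a word in brackets, bars and bullets, in which the brackets match and every bar lies inside brackets. A \emph{plateau} is a gap between consecutive letters other than bullets, including the two outer gaps. Let $e_i$ be the number of bullets on the $i$-th plateau.

\begin{definition}
A \emph{zigzag} $C$ of this shape assigns a vector space $C_i$ to each plateau, with zero at both ends. At an opening bracket, $C_i\subset C_{i+1}$ is a hyperplane. At a closing bracket, $C_{i+1}\subset C_i$ is a hyperplane. At a bar, $C_i=C_{i+1}$. The \emph{level} of a plateau is $\dim C_i$.

A point of $S(C)$ consists of quadratic forms $Z_i$ on the $C_i$ and a linear form $y_i\in C_i^*$ for each bar. The $Z_i$ must be compatible with restriction at the brackets, and satisfy $Z_{i+1}=Z_i+y_i^2$ at the bars. Put $\G(C)=\bigotimes_i\G(Z_i)^{\otimes e_i}$.
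\end{definition}

If condition (b) holds, we may order the arcs of $\phi$ so that they close in the order in which they open. Let $C^\phi_i$ have as a basis the arcs that are open on the $i$-th plateau. This zigzag depends only on $w(\phi,\psi)$.

\begin{proposition}\label{reduce}
$\G_{\phi,\psi}$ is primitive if and only if (b) and (d) hold and $\G(C^\phi)$ is primitive.
\end{proposition}

\begin{proof}
We have $E=\bigoplus_wF^{a_w+1/2}\otimes w^*$, over the basis of $V_\psi$. The form pairs the summands of $w$ and $w^\dagger$ by the restriction of $\beta$.

Let $s\prec t$ be basis vectors of $V_\phi$ that are not points, with $s\neq t^\dagger$. Consider the line in $S_\phi$ with coordinate $y(t,s^\dagger)$. Along it only the pairing of $\langle t,s\rangle$ with $\langle s^\dagger,t^\dagger\rangle$ varies. Its restriction to two steps of the filtration has constant rank unless these steps cut out $\langle t\rangle$ and $\langle s^\dagger\rangle$. So $q$ has constant rank on the line unless $s\prec w\prec t$ for some $w$.

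By Lemma~\ref{basic}, primitivity forces such a $w$ to exist. For non-integral $s$ and $t$, so does (d). As $w$ is unitary, its existence gives $\re(a_s-c_s)<0<\re(a_t-c_t)$. This excludes nested arcs, and it excludes chains $s\prec v\prec t$ of non-integral vectors. We may therefore assume that neither occurs.

The sheaf is the external product of its integral and non-integral parts. In the latter, split off the complement of $R^\circ$. Each non-linear term of the resulting Schur complement contains a product $y(t,v^\dagger)y(v,s^\dagger)$, which vanishes because there are no chains. By Lemma~\ref{basic}(4), this part is primitive exactly when (d) holds.

In the integral part, represent an arc by its basis vector with $a_v>c_v$. The coordinates on the slice are the entries $Y(v,v')=y(v,v')$ for overlapping arcs, and $y_f(v)=y(v,f)$ for points $f$ under the arc $v$. A point $t$ of $\psi$ contributes the restriction of $\beta$ to $F^{t+1/2}$. The arcs lying beyond $t$ split off as hyperbolic planes. Splitting off the points beyond $t$ then leaves the form $Y-\sum_{f>t}y_f^2$ on the span of the arcs over $t$. Defining $Z_i$ by this formula on every plateau identifies the slice with $S(C^\phi)$, and the sheaf with a shift of $\G(C^\phi)$.
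\end{proof}

\section{Balanced words give quotients}

\begin{lemma}\label{kill}
Let $K$ be a complex on $(S,0)$ with one-dimensional stalk at $0$. Let $Z$ be a family of quadratic forms on a space $C$, vanishing at $0$. Put $B_u=\{y:Z_y(u,\cdot)=0\}$. If $K|_{B_u}$ is primitive for almost all $u\in C$, then $\G(Z)\otimes K$ is primitive.
\end{lemma}

\begin{proof}
Suppose not, and take $\G(Z)\otimes K\to A$ with $A\in{}^pD^{>k}$ as in \eqref{test}. Fix a Whitney stratification adapted to $A$, and put $g_u(y)=Z_y(u,u)$. The derivative of $g_u(y)$ in $u$ is non-zero for $y\notin B_u$. By Sard's theorem, for almost all $u$ the function $g_u$ is a stratified submersion at each point of $g_u^{-1}(0)\setminus B_u$.

The vanishing cycles $A'=(R\Gamma_{\{\re g_u\le0\}}A)|_{g_u^{-1}(0)}$ are then supported in $B_u$. They lie in ${}^pD^{>k}$ \cite[\S10.3]{KS90}. By (G4) and adjunction we get a morphism $K|_{B_u}[-2\dim C]\to A'$. It is non-zero at $0$, because its composite with $A'_0\to A_0$ is non-zero. By \eqref{test}, $K|_{B_u}$ is not primitive.
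\end{proof}

\begin{lemma}\label{parity}
If the coranks of $Z$ and $Z+y^2$ have the same parity, then their kernels are equal and $y$ vanishes on them.
\end{lemma}

\begin{proof}
If $y$ is non-zero on one kernel, the other kernel is the hyperplane in it cut out by $y$. If $y$ vanishes on both kernels, they coincide.
\end{proof}

\begin{proposition}\label{sufficient}
If $C$ is a zigzag of balanced shape, then $\G(C)$ is primitive.
\end{proposition}

\begin{proof}
We use induction on the number of brackets. Let $h$ be the highest level. If $h\le1$, every plateau of level $1$ carries a bullet. Applying Lemma~\ref{kill} to one bullet on each reduces us to the locus where all $Z_i$ vanish. This locus is a single point, so the claim holds.

Let $h\ge2$. Call a maximal sequence of consecutive plateaus of level $h$ a \emph{run}. Its plateaus are separated by bars. Each of them is the interior of a matched pair, so it carries a bullet.

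Choose a matched pair $\mathfrak r$ of level $h-1$ that encloses a run. It encloses more bullets than plateaus of level $h$. Hence some run inside $\mathfrak r$ has a plateau $i$ with one of the following properties:
\begin{itemize}
\item $e_i\ge2$;
\item $i$ is adjacent to a plateau of level $h-1$ that carries a bullet.
\end{itemize}
Write $\G(C)=\G(Z_i)\otimes K$. Let $u\in C_i$ lie outside the two hyperplanes at the ends of the run. By Lemma~\ref{kill} it suffices to show that $K|_{B_u}$ is primitive.

Split each factor of $K$ under $-1$, and let $K^+$ be the product of the summands that are non-zero at $0$. By (G1), wherever $K^+$ is non-zero, the form at each remaining bullet has even rank.

At such a point of $B_u$, every form of the run has even rank. This is clear except for $Z_i$ in the second case. There $u\in\ker Z_i$, so $Z_i$ has the same rank as its restriction to the adjacent hyperplane, which carries a bullet. By Lemma~\ref{parity}, all forms of the run, and all $y$ at its bars, vanish on $u$.

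Let $B'\subset B_u$ be the closed subset defined by these conditions. We have shown that $K^+|_{B_u}$ is supported in $B'$. By Lemma~\ref{basic}(1), it suffices to show that $K|_{B'}$ is primitive.

Replace the spaces of the run by $C_i/\C u$, and identify this quotient with the two adjacent hyperplanes. We get a zigzag $C'$ with $S(C')=B'$, and $K|_{B'}$ is a shift of $\G(C')$. Its word is obtained by deleting the two outer brackets of the run and one bullet on the plateau $i$.

This word is balanced. If the run had $k$ bars, they now divide $\mathfrak r$ into $k+1$ matched pairs. Each of these has a bullet of its own on level $h-1$, by the choice of $i$. The other runs keep their bullets. Each pair that encloses $\mathfrak r$ loses one pair and one bullet. The induction hypothesis now applies.
\end{proof}

\section{Quotients give balanced words}

\subsection{An inequality from translation functors}
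Let $n=n'+1$. Let $T_a$ be the translation functor for $G$ that raises one exponent $a$ to $a+1$. For the use of these functors at regular parameters, see \cite{KSp25}.

\begin{lemma}\label{capelli}
Suppose $\Hom_{G'}(\pi,\sigma)\ne0$, with both infinitesimal characters integral. Let $\alpha<\beta$ be exponents of $\pi$. Let $N$ and $e$ be the numbers of exponents of $\pi$ and of $\sigma$ in $[\alpha,\beta]$. Then some composite of the $T_a$ with $\alpha\le a<\beta$ takes $\pi$ to a non-zero module in which the exponent $\beta$ has multiplicity at least $N-e$.
\end{lemma}

\begin{proof}
Let $M$ be irreducible with exponents $x_i$, and let $y_j$ be the exponents of $\sigma$. Let $\ell:M\to\sigma$ be a non-zero map of $\mathfrak{gl}_{n-1}$-modules. Let $v_0\in\C^n$ and $v_0^*$ be the vector and covector fixed by $G'$, and let $X=\Omega+\frac n2$ on $\C^n\otimes M$. Cramer's rule for the Capelli determinant \cite[Chapter 7]{Mo07} gives, for $v\in M$,
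\[(v_0^*\otimes\ell)\bigl((z-X)^{-1}(v_0\otimes v)\bigr)=\frac{\prod_j(z-y_j)}{\prod_i(z-x_i-\frac12)}\,\ell(v).\]

Suppose that $a$ occurs more often among the $x_i$ than $a+\hf$ does among the $y_j$. Then the right side has a pole at $z=a+\hf$. So $v_0^*\otimes\ell$ is non-zero on the corresponding generalized eigenspace of $X$, which is $T_aM$. Some composition factor of $T_aM$ therefore has a non-zero map to $\sigma$.

Apply this step as often as possible for $a=\alpha,\alpha+1,\dots,\beta-1$ in turn. At most $e$ exponents are left behind.
\end{proof}

\subsection{A bound from the annihilator}
Let $\pi$ have regular integral infinitesimal character. Let $\iota$ be the involution of its exponents that exchanges the ends of each arc. The points carry the signs of the discrete series $\pi_0$. Call a sequence of exponents $x_1<x_2<\cdots$ \emph{admissible} if $\iota x_1<\iota x_2<\cdots$, and any two consecutive terms that are both points have opposite signs.

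\begin{lemma}\label{annihilator}
Suppose that a composite of the $T_a$ with $\alpha\le a<\beta$ takes $\pi$ to a non-zero module with an exponent of multiplicity $D$. Then $[\alpha,\beta]$ contains an admissible sequence of length $D$.
\end{lemma}

\begin{proof}
Take a generic conormal vector to the $K_\C$-orbit attached to $\pi$ in the flag variety. It is a flag together with a nilpotent operator $\xi$. Its Steinberg tableau is the tableau of the annihilator of $\pi$ \cite{Tr99}. The Jordan type of $\xi$ on the subquotient of the flag belonging to $[\alpha,\beta]$ is the shape of the rectified subtableau \cite{vL00}.

This shape labels the cell obtained by restricting the left cell of the annihilator to the symmetric group of the interval \cite{BV83}. Whether a translation functor kills $\pi$ depends only on the annihilator, and is governed by the cell order \cite{Vo80}. So a non-zero translate with an exponent of multiplicity $D$ requires a Jordan block of size at least $D$ on that subquotient.

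The flag has a basis $v_x$, indexed by the exponents, on which the Cartan involution acts by $v_x\mapsto v_{\iota x}$ for the ends of arcs and by the sign for points. The operator $\xi$ is strictly triangular and anticommutes with this involution. Hence its entry at $x<x'$ vanishes unless $x,x'$ is admissible. A non-zero entry of $\xi^{D-1}$ on the subquotient gives the required sequence.
\end{proof}

\subsection{A combinatorial lemma}
Consider a word whose letters are at distinct positions and whose arcs close in the order in which they open. Give the bars the signs of Remark~\ref{signs}. Inside brackets, two bars then have opposite signs exactly when the total number of bars and bullets between them is even.

Let $\mathfrak r$ be a minimal matched pair that violates the balancing condition. Suppose that it contains $k\ge2$ matched pairs, itself included. The inner pairs satisfy the condition. So $\mathfrak r$ encloses exactly $e=k-1$ bullets, and these can be assigned bijectively to the inner pairs, each bullet lying inside its pair.

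Call the part of the word between the two end letters of $\mathfrak r$, inclusive, the \emph{window}. Let $N$ be its number of letters other than bullets.

\begin{lemma}\label{chains}
Every admissible sequence $\mathcal A$ in the window has length less than $N-e$.
\end{lemma}

\begin{proof}
In this proof, ``brackets'' does not include bars. Let $b-1$ be the number of interior opening brackets, which is also the number of interior closing brackets. With $g$ interior bars we have $k=b+g$ and $N=2k-g$. Thus $N-e=b+1$, and we must show $|\mathcal A|\le b$. Note that $\mathcal A$ contains at most one end of each arc.

Suppose first that $\mathcal A$ contains no bar. Cut the window just before the first opening bracket in $\mathcal A$, or at its right end if there is none. The terms before the cut are closing brackets. The terms after it belong to arcs that open after it. The window has at most $b$ closing brackets before the cut and opening brackets after it in total. So $|\mathcal A|\le b$.

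Now let $f_1<\dots<f_r$ be the bars in $\mathcal A$. No term of $\mathcal A$ is an end of an arc over some $f_i$. Let $n_i$ be the number of opening brackets between $f_i$ and $f_{i+1}$, and let $c_i$ count those whose arcs cover $f_{i+1}$. Let $\lambda-1\geq0$ be the number of interior opening brackets before $f_1$, minus the number of closing brackets before $f_1$ in the window.

Count the terms before $f_1$ by the closing brackets of their arcs, and the other terms that are not bars by their opening brackets. This gives
\[|\mathcal A|\le r+b-\lambda-\sum c_i.\]
It suffices to prove $r\le\lambda+\sum c_i$. This is clear for $r=1$.

The open arcs are always those opened most recently. So $c_i=\min(n_i,h_i)$, where $h_i\geq1$ is the level at $f_{i+1}$. If $r=2$ and $f_1,f_2$ are the ends of $\mathfrak r$, then $n_1\ge1$ because $k\geq2$, and the inequality holds. We exclude this case.

Let the $i$-th \emph{segment} run from the opening half of $f_i$ to the closing half of $f_{i+1}$. Let $m_i$ be the number of matched pairs that open in it and do not close in it. Then $m_i\le n_i$ and $m_i<h_i$, so $c_i\ge m_i$. Let $x_i$ be the number of its bullets that are assigned to pairs not contained in it.

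Such a pair either opens before $f_1$ and closes after it, or is counted by some $m_j$. There are $\lambda-1+\sum m_j$ pairs of these two kinds. One of them is $\mathfrak r$, which has no bullet assigned to it. Hence
\begin{equation}\label{foreign}
\sum x_i\le\lambda-2+\sum m_i.
\end{equation}

We claim that $c_i-m_i+x_i\ge1$. If $\mathcal A$ has a term between $f_i$ and $f_{i+1}$, its arc lies between them. Then $c_i<n_i$, so $c_i=h_i>m_i$. Otherwise $f_i$ and $f_{i+1}$ have opposite signs. If there are $g_i$ bars between them, the segment has $1+g_i+n_i-m_i+x_i$ bullets. So $n_i-m_i+x_i$ is odd. Thus either $x_i\ge1$, or $n_i>m_i$ and hence $c_i>m_i$. This proves the claim.

Summing over $i$ and using \eqref{foreign} gives $r-1\le\lambda-2+\sum c_i$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proposition}\label{necessary}
If (b) holds and $\G(C^\phi)$ is primitive, then $w(\phi,\psi)$ is balanced.
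\end{proposition}

\begin{proof}
First suppose that an innermost matched pair has no bullet on its plateau $i$. We give a smooth curve in $S(C^\phi)$, with parameter $s$, on which all forms except $Z_i$ vanish. Let $z$ and $z'$ be equations of the hyperplanes at the left and right end letters, when these are brackets.
\begin{itemize}
\item For two brackets, take $Z_i=szz'$.
\item For a bracket followed by a bar, take $Z_i=-s^2z^2$ and $y=sz$.
\item For a bar followed by a bracket, take $Z_i=s^2z'^2$ and $y=sz'$.
\item For two bars, take any linear form $\eta\neq0$, put $Z_i=s^2\eta^2$, and take $y=s\eta$ and $y=\sqrt{-1}\,s\eta$ at the two bars.
\end{itemize}
The sheaf is constant on this curve, which contradicts Lemma~\ref{basic}.

So if the word is not balanced, a minimal violating pair has $k\geq2$. The sheaf depends only on the word. We may therefore replace $(\phi,\psi)$ by integral parameters with the same word inside the brackets and with distinct exponents. After adding distant points we may also assume $n=n'+1$.

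By Proposition~\ref{reduce}, Theorem~\ref{criterion} and Remark~\ref{signs}, there are $\pi$ and $\sigma$ with these parameters, with the signs of that remark, such that $\Hom_{G'}(\pi,\sigma)\ne0$. Lemmas~\ref{capelli} and~\ref{annihilator} give an admissible sequence of length $N-e$ in the window of the violating pair. This contradicts Lemma~\ref{chains}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{criterion}, $m(\pi,\sigma)\ne0$ exactly when (a) holds and $\G_{\phi,\psi}$ is primitive. By Proposition~\ref{reduce}, primitivity amounts to (b), (d) and the primitivity of $\G(C^\phi)$. The last condition is equivalent to (c), by Propositions~\ref{sufficient} and~\ref{necessary}.
\end{proof}

\end{document}
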